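\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}\par\nopagebreak\smallskip}

\begin{document}

\begin{center}
{\large\textbf{Note on subsymmetric sequences and\\ the first $\omega$-Erd\H{o}s cardinal}}
\end{center}
\begin{center}
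Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small \textsc{Abstract}. We determine how large a Banach space without
subsymmetric basic sequences can be. For every infinite cardinal $\kappa$
below the first $\omega$-Erd\H{o}s cardinal there is a reflexive, and even a
uniformly convex, space of density $\kappa$ containing no such sequence. By a
theorem of Ketonen this bound is sharp. Reflexive examples were previously
known below the first Mahlo cardinal.}

\section{Preliminaries}

Tsirelson's space \cite{ts,fj} shows that an infinite dimensional Banach space
need not contain a subsymmetric basic sequence. On the other hand, Ketonen
\cite{ke} proved that such a sequence exists once the density of the space is
large enough. This raises the problem of finding the least density which
forces a subsymmetric sequence, in general and among reflexive spaces. Odell
\cite{o} constructed a space of density continuum without subsymmetric
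sequences, and Argyros and Motakis \cite{am} constructed a reflexive one.
Lopez-Abad and Todorcevic \cite{lot} showed that Ketonen's bound is exact for
the weaker problem of finding a subsymmetric \emph{subsequence} of a long
weakly null sequence. For whole spaces, the best bounds known to us are those
of Ketonen and of Brech, Lopez-Abad and Todorcevic.

\begin{theorem}\label{known}
\textup{(i) \cite{ke}} Every Banach space whose density is at least the first
$\omega$-Erd\H{o}s cardinal contains a subsymmetric sequence.

\textup{(ii) \cite{blt}} For every infinite cardinal $\kappa$ below the first
Mahlo cardinal there is a reflexive space of density $\kappa$ without
subsymmetric sequences.
\end{theorem}

The gap between these bounds is wide: below the first $\omega$-Erd\H{o}s
cardinal there are many Mahlo and even weakly compact cardinals, see
\cite{kan}. Our main result closes the gap by showing that (i) is optimal.
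Given $\alpha<\omega_1$, the examples can be chosen reflexive, with an
$\ell_1^\alpha$-spreading model in every normalized weakly null sequence. In
the last section we obtain uniformly convex examples.

Part of our argument resembles a scheme of Pelczar \cite{p}. There, norms measuring
$\ell_1$-behaviour of increasing order are compared on convex combinations
whose coefficients are small on a compact family, and bounded distortion
carries one estimate through all the orders. We also use a sequence of norms and
such convex combinations, together with a combinatorial
property, called gluing below, which turns mass seen by one norm of the
sequence into a lower $\ell_1$-estimate for a later one.

Combining such norms by means of a Tsirelson space is the method of
\cite{am,blt}. Gluing is a weak form, for measures, of the multiplication of
families in \cite{blt}, where families on trees are also built from families
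on chains and on immediate successors. The new point is that the weak form can
be achieved up to the first $\omega$-Erd\H{o}s cardinal. For this we iterate
the ramification argument of Erd\H{o}s and Rado \cite{er}. The idea of encoding
a colouring in a sequence of trees, with successor nodes of each tree mapped
into the next one, is due to Kaplan and Shelah \cite{ks}, who used it in model
theory. No result of \cite{blt} or \cite{ks} is needed in the proofs.

\medskip

We fix the notation. By $[\Gamma]^{<\infty}$ we denote the family of finite
subsets of $\Gamma$. A cardinal $\kappa$ satisfies
$\kappa\to(\omega)^{<\omega}$ if for every $c:[\kappa]^{<\infty}\to\{0,1\}$
there is an infinite \emph{homogeneous} set $H\subset\kappa$, that is, one on
whose finite subsets $c(u)$ depends only on $\#u$. The least such cardinal,
if there is one, is the \emph{first $\omega$-Erd\H{o}s cardinal}
$\kappa(\omega)$. We write $\kappa<\kappa(\omega)$ when the relation fails for
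$\kappa$, whether or not $\kappa(\omega)$ exists.

A family $\cF\subset[\Gamma]^{<\infty}$ is \emph{hereditary} if it is closed
under taking subsets. A hereditary family is \emph{compact} in $2^\Gamma$
exactly when no infinite set has all its finite subsets in $\cF$. We use
Pt\'ak's lemma \cite{pt} in the following form: if $\cG$ is a compact
hereditary family on $\N$, $M\subset\N$ is infinite and $\varepsilon>0$, then
some finitely supported probability measure on $M$ gives mass less than
$\varepsilon$ to each member of $\cG$.

Throughout the paper $1\le\alpha<\omega_1$ is fixed and $\cS_\alpha$ is the
Schreier family of order $\alpha$ \cite{aa}. It is compact, hereditary and
spreading, and it contains all singletons and sets of every finite size. The
Tsirelson space $T_\alpha=T(\cS_\alpha,1/2)$ is reflexive and has a normalized
$1$-unconditional basis $(\tau_j)$. Its successive blocks $w_1,\dots,w_n$
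satisfy $\|\sum w_i\|\ge\frac12\sum\|w_i\|$ whenever
$\{\min\supp w_i:i\le n\}\in\cS_\alpha$, see \cite{fj,otw,at}.

A normalized basic sequence is \emph{subsymmetric} if, for some $K$, it is
$K$-equivalent to each of its subsequences. Including unconditionality in the
definition changes none of the statements of this paper. A sequence $(x_k)$
\emph{generates an $\ell_p^\alpha$-spreading model} if, for some $C$ and all
$E\in\cS_\alpha$, the sequence $(x_k)_{k\in E}$ is $C$-equivalent to the unit
vector basis of $\ell_p^{\#E}$.

\begin{proposition}\label{easy}
Let $1\le p<\infty$ and let $X$ be a reflexive space not containing $\ell_p$.
If every normalized weakly null sequence in $X$ has a subsequence generating an
$\ell_p^\alpha$-spreading model, then $X$ has no subsymmetric sequence.
\end{proposition}

\begin{proof}
A subsymmetric sequence in $X$ is weakly null by reflexivity. Hence it has
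arbitrarily long finite subsequences which are $C$-equivalent to the basis of
$\ell_p^n$, with one $C$. Its initial segments are then $CK$-equivalent to
these bases, so it spans $\ell_p$.
\end{proof}

From now on \emph{measure} means a finitely supported probability measure.

\begin{definition}
A \emph{scale} on a set $\Gamma$ is an increasing sequence $(\cF_j)_{j\ge0}$ of
hereditary families of finite subsets of $\Gamma$, each containing all
singletons. It is \emph{compact} if every $\cF_j$ is compact.

A sequence of measures $(\mu_k)$ on $\Gamma$ is \emph{glued} by the scale if
there are $k_1<k_2<\dots$, sets $S_i\subset\supp\mu_{k_i}$ and an index $j$
such that
\[
\inf_i\mu_{k_i}(S_i)>0\qquad\text{and}\qquad
\bigcup_{i\in E}S_i\in\cF_j\quad\text{for all }E\in\cS_\alpha .
\]
The scale is \emph{gluing} if it glues every sequence of measures whose supports
are pairwise disjoint and belong to one family $\cF_j$. A set is \emph{good} if
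it carries a compact gluing scale.
\end{definition}

A \emph{part} of $(\mu_k)$ is a sequence obtained by passing to a subsequence
and conditioning the measures on sets whose masses are bounded away from zero.
If a part is glued, so is the original sequence. Finite sets and subsets of
good sets are good.

\begin{remark}\label{double}
A good set carries a compact gluing scale such that the union of any two members
of $\cF_j$ belongs to $\cF_{j+1}$. To see this, replace $\cF_j$ by the family
of unions of at most $2^j$ of its members. If all finite subsets of an infinite
set belong to the new family, a limit of the decompositions along an
ultrafilter divides that set into $2^j$ pieces, each having all its finite
subsets in $\cF_j$. So compactness is preserved. Gluing is preserved because
each measure can be conditioned on the heaviest of its $2^j$ pieces.
\end{remark}

\section{Main result}

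\begin{theorem}\label{main}
Let $\omega\le\kappa<\kappa(\omega)$ and $1\le\alpha<\omega_1$. There is a
reflexive Banach space $X$ of density $\kappa$, with a $1$-unconditional basis
$(e_\gamma)_{\gamma<\kappa}$, in which every normalized weakly null sequence
has a subsequence generating an $\ell_1^\alpha$-spreading model. In particular
$X$ contains no subsymmetric sequence.
\end{theorem}

Together with Theorem \ref{known}(i) and Theorem \ref{uc} below, this gives the
exact value of the critical density.

\begin{corollary}
For an infinite cardinal $\kappa$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\kappa\to(\omega)^{<\omega}$;
\item[(ii)] every Banach space of density $\kappa$ contains a subsymmetric
sequence;
\item[(iii)] every reflexive space of density $\kappa$ contains a subsymmetric
sequence;
\item[(iv)] every uniformly convex space of density $\kappa$ with an
unconditional basis contains a subsymmetric sequence.
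\end{enumerate}
\end{corollary}

Thus the densities of spaces without subsymmetric sequences are bounded if and
only if an $\omega$-Erd\H{o}s cardinal exists. Theorem \ref{main} rests on the
following combinatorial statement.

\begin{theorem}\label{comb}
If $\omega\le\kappa<\kappa(\omega)$, then $\kappa$ and $2^\kappa$ are good.
\end{theorem}

\noindent\emph{Proof of Theorem \ref{main} from Theorem \ref{comb}.}
Take a scale $(\cF_j)$ on $\kappa$ as in Remark \ref{double}. For
$x\in c_{00}(\kappa)$ put
\begin{equation}\label{norm}
|x|_j=\max_{A\in\cF_j}\sum_{\gamma\in A}|x(\gamma)|,\qquad
V(x)=\sum_{j\ge1}\Big(\frac34\Big)^j|x|_j\,\tau_j,\qquad
\|x\|=\|V(x)\|_{T_\alpha}.
\end{equation}
The series converges, since $|x|_j\le\sum_\gamma|x(\gamma)|$. Let $X$ be the
completion of $c_{00}(\kappa)$ in this norm. The unit vectors form a
$1$-unconditional basis, so $X$ has density $\kappa$. The norms $|\cdot|_j$
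increase with $j$, and $|x|_j\le(4/3)^j\|x\|$ for $j\ge1$.

\begin{lemma}\label{spread}
Let $(x_k)\subset c_{00}(\kappa)$ be normalized and disjointly supported. Then
a subsequence generates an $\ell_1^\alpha$-spreading model. If
$\lim_k|x_k|_j=0$ for all $j$, then a subsequence is equivalent to a block
sequence in $T_\alpha$.
\end{lemma}

\begin{proof}
Suppose first that $|x_k|_j>\varepsilon>0$ for some $j$ and infinitely many $k$.
For these $k$ take $A_k\in\cF_j$, $A_k\subset\supp x_k$, attaining $|x_k|_j$, and
let $\mu_k$ be the measure on $A_k$ proportional to $|x_k(\cdot)|$. Gluing
provides $(k_i)$, $c>0$ and $j'\ge1$ such that, for $E\in\cS_\alpha$,
\[
\Big\|\sum_{i\in E}a_ix_{k_i}\Big\|\ge
\Big(\frac34\Big)^{j'}\Big|\sum_{i\in E}a_ix_{k_i}\Big|_{j'}\ge
\Big(\frac34\Big)^{j'}c\,\varepsilon\sum_{i\in E}|a_i| .
\]

In the remaining case the normalized vectors $v_k=V(x_k)$ tend to zero
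coordinatewise. Passing to a subsequence, choose restrictions $w_k$ of $v_k$ to
successive finite intervals with $\|v_k-w_k\|\le2^{-k-1}$. Coordinatewise we
have $\sum|a_k|w_k\le V(\sum a_kx_k)\le\sum|a_k|v_k$. Therefore
\[
\Big\|\sum a_kw_k\Big\|\le\Big\|\sum a_kx_k\Big\|\le
\Big\|\sum a_kw_k\Big\|+\frac12\max_k|a_k|\le2\Big\|\sum a_kw_k\Big\| .
\]
Since $\cS_\alpha$ is spreading, $(w_k)$ generates an
$\ell_1^\alpha$-spreading model.
\end{proof}

The next lemma supplies the convex combinations; compare the choice of
coefficients in the limit step of \cite{p}.

\begin{lemma}\label{convex}
Let $(x_k)\subset c_{00}(\kappa)$ be normalized and disjointly supported. For
all $j,n\ge1$ and $\varepsilon>0$ there is a convex combination $y$ of
$(x_k)_{k\ge n}$ with $|y|_j<\varepsilon$.
\end{lemma}

\begin{proof}
Let $\cG$ consist of the sets $\{k:A\cap\supp x_k\ne\emptyset\}$, $A\in\cF_j$.
This family is hereditary. It is also compact. Otherwise K\"onig's lemma would
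select one point from each of infinitely many supports so that all finite sets
of selected points belong to $\cF_j$. By Pt\'ak's lemma choose convex
coefficients $(a_k)_{k\ge n}$ of total weight less than $(3/4)^j\varepsilon$ on
each member of $\cG$, and put $y=\sum a_kx_k$.
\end{proof}

If $X$ were not reflexive, neither would be the span of some countable set of
unit vectors. By James' theorem \cite[Section 1.c]{lt1}, some normalized
disjointly supported $(x_k)\subset c_{00}(\kappa)$ would be equivalent to the
basis of $c_0$ or $\ell_1$. Lemma \ref{spread} excludes $c_0$. In the $\ell_1$
case Lemma \ref{convex} gives successive convex combinations $y_n$ with
$|y_n|_n\to0$. They are still equivalent to the basis of $\ell_1$, so by Lemma
\ref{spread} the reflexive space $T_\alpha$ contains $\ell_1$, a contradiction.

Finally, every normalized weakly null sequence in $X$ has a subsequence
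equivalent to a normalized disjointly supported sequence in $c_{00}(\kappa)$.
Lemma \ref{spread} and Proposition \ref{easy} finish the proof. \qed

\medskip

\noindent\emph{Proof of Theorem \ref{comb}.}
The proof is an induction on $\kappa$, and its plan is as follows. We represent
points as branches of a tree. An infinite set of branches contains either a fan
or a comb. Fans are handled by the inductive hypothesis. A comb is projected
onto its spine, and the resulting nodes are interpreted as branches again. A
union of many sets is admitted to the next family of the scale if it can be
projected injectively many times. This produces a gluing scale, which is
compact unless some infinite set can be projected injectively any number of
times. A colouring without infinite homogeneous sets will exclude this.

\step{Scales on products}

Let $\theta$ be an ordinal and let $D_\xi$, $\xi<\theta$, be nonempty good sets
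with compact gluing scales $(\cD^\xi_j)_j$. Put $P=\prod_{\xi<\theta}D_\xi$. We
regard $P$ and the sets $D_\xi$ as pairwise disjoint. A \emph{node} is a
restriction $t=x\res\xi$, where $x\in P$ and $\xi\le\theta$. Its \emph{length}
is $\xi$, and its \emph{cone} $[t]$ is the set of points extending it. Let
$\Delta(x,y)$ be the first coordinate at which $x$ and $y$ differ, with
$\Delta(x,x)=\theta$.

Assume that we are given a map $G$ from the nodes of successor length to $P$ such
that
\begin{equation}\label{chain}
G(s)\ne G(t)\quad\text{whenever $s$ is a proper initial segment of $t$.}
\end{equation}
For $b\in P$ define the \emph{projection}
\[
\pi_b:P\setminus\{b\}\to P,\qquad \pi_b(x)=G\big(b\res(\Delta(x,b)+1)\big).
\]
By \eqref{chain}, $\pi_b(x)=\pi_b(y)$ if and only if $\Delta(x,b)=\Delta(y,b)$.
Moreover
\begin{equation}\label{agree}
\begin{aligned}
\Delta(x,b)<\Delta(b,b')&\ \Longrightarrow\ \pi_{b'}(x)=\pi_b(x),\\
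\Delta(x,b)>\Delta(b,b')&\ \Longrightarrow\ \Delta(x,b')=\Delta(b,b').
\end{aligned}
\end{equation}
For a node $t$ of length $\xi<\theta$ define the \emph{evaluation}
$\chi_t:[t]\to D_\xi$ by $\chi_t(x)=x(\xi)$.

An \emph{inner chart of length $n\ge0$} is a composition of $n$ projections; for
$n=0$ it is the identity. A \emph{terminal chart of length $n$} is an inner
chart of length $n$ followed by an evaluation. Charts are partial maps, and
whenever we say that a chart is injective on a set, it is understood to be
defined there. The \emph{depth} $d(A)\le\infty$ of a finite set $A\subset P$ is
the supremum of the lengths of inner charts injective on $A$. If $n\le d(A)$,
some inner chart of length exactly $n$ is injective on $A$. An infinite set is
\emph{persistent} if all its finite subsets have infinite depth.

\begin{proposition}\label{product}
Every subset of $P$ containing no persistent set is good.
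\end{proposition}

To prove this we define a scale $(\cA_j)$ on $P$. Let $\cA_0$ consist of the sets
with at most one element. A finite set $A$ belongs to $\cA_{j+1}$ if one of the
following conditions holds.
\begin{enumerate}
\item[(A1)] Some chart $\varphi$ of length at most $j$ is defined on $A$, all
fibres $A\cap\varphi^{-1}(y)$ belong to $\cA_j$, and $\varphi(A)$ belongs to
$\cA_j$ (if $\varphi$ is inner) or to $\cD^\xi_j$ (if $\varphi$ takes values in
$D_\xi$).
\item[(A2)] $A=\bigcup_{m\in E}A_m$, where $E\in\cS_\alpha$, $A_m\in\cA_j$, and
\[
d\Big(\bigcup_{m\in E,\ m\ge n}A_m\Big)\ge n\qquad\text{for every }n\in E .
\]
\end{enumerate}
These families are hereditary, and the identity chart shows that they increase.
Proposition \ref{product} follows from Lemmas \ref{compact} and \ref{gluing}
below, by restricting the scale to the given subset.

A \emph{fan} is a set on whose pairs of distinct points $\Delta$ is constant. A
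projection takes at most two values on a fan. A \emph{comb with spine $b$} is a
sequence $(x_k)$ for which $\Delta(x_k,b)$ is strictly increasing.

\begin{lemma}\label{ramsey}
Every sequence of distinct points of $P$ has a subsequence which is a fan or a
comb.
\end{lemma}

\begin{proof}
Write $\Delta_{kl}=\Delta(x_k,x_l)$. For $k<l<m$ the two smallest of
$\Delta_{kl},\Delta_{km},\Delta_{lm}$ are equal. By Ramsey's theorem we may
assume that all triples have the same pattern. If all three ordinals are equal,
we have a fan. The pattern $\Delta_{km}=\Delta_{lm}<\Delta_{kl}$ gives an
infinite decreasing sequence of ordinals. The pattern
$\Delta_{kl}=\Delta_{lm}<\Delta_{km}$ gives
$\Delta_{24}=\Delta_{12}=\Delta_{23}<\Delta_{24}$. In the last case
$\Delta_{kl}=\delta_k$ for $l>k$, with $(\delta_k)$ strictly increasing. The
nodes $x_{k+1}\res(\delta_k+1)$ then form a chain, and any point extending them
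all is a spine.
\end{proof}

\begin{lemma}\label{compact}
If all finite subsets of an infinite set $B\subset P$ belong to $\cA_j$, then $B$
contains a persistent set.
\end{lemma}

\begin{proof}
There is no such $B$ for $j=0$. Assume the lemma for $j$ and consider
$\cA_{j+1}$. We may suppose that $B$ is the union of an increasing sequence of
finite sets $B_r$. Fix a free ultrafilter $\cU$ on $\N$; ``most $r$'' refers to
$\cU$.

Suppose that for most $r$ the set $B_r$ satisfies (A2), with witnesses $E^r$ and
$(A^r_m)$. By compactness of $\cS_\alpha$, the sets $E^r$ converge along $\cU$ to
a finite set $E$. For $x\in B_r$ choose $m_r(x)\in E^r$ with
$x\in A^r_{m_r(x)}$. Then $\lim_\cU m_r(x)\in E\cup\{\infty\}$, so this limit
takes one value on an infinite set $B'\subset B$. If the value is finite, all
finite subsets of $B'$ are in $\cA_j$ and the inductive hypothesis applies. If
it is infinite, the depth condition in (A2) shows that $B'$ is persistent.

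Otherwise, for most $r$ the set $B_r$ satisfies (A1) with a chart $\varphi_r$ of a
fixed length $n$ and a fixed kind, inner or terminal. Call $x$ and $y$
equivalent if $\varphi_r(x)=\varphi_r(y)$ for most $r$. If some class is
infinite, all its finite subsets are in $\cA_j$ and we are done. If not, a set of
representatives is an infinite set $B'$ with the following property:
\begin{itemize}
\item[$(*)_n$] every finite subset of $B'$ is mapped injectively, by a chart of
length $n$ and of the given kind, onto a member of $\cA_j$ or of some
$\cD^\xi_j$, respectively.
\end{itemize}
We show by induction on $n$ that an infinite set with $(*)_n$ contains a
persistent set.

For inner charts and $n=0$ this is the lemma for $j$. For terminal charts
$(*)_0$ is impossible. Indeed, fix distinct $x,y\in B'$. Every evaluation
injective on a set containing $x,y$ is taken at the coordinate
$\xi=\Delta(x,y)$. So $\{z(\xi):z\in B'\}$ would be an infinite set with all its
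finite subsets in $\cD^\xi_j$.

Let $n>0$. No projection is injective on three points of a fan, so by Lemma
\ref{ramsey} the set $B'$ contains a comb $(y_k)$, with a spine $b$. Suppose that
$\pi_{b'}$ is injective on $\{y_1,\dots,y_{l+2}\}$. By \eqref{agree}, at most one
of these points has $\Delta(y_k,b)>\Delta(b,b')$. Hence
$\Delta(y_l,b)<\Delta(b,b')$, and $\pi_{b'}(y_k)=\pi_b(y_k)$ for $k\le l$. It
follows that the infinite set $\{\pi_b(y_k):k\in\N\}$ satisfies $(*)_{n-1}$, and
so it contains a persistent set. The preimage of that set in the comb is
persistent too.
\end{proof}

We say that a sequence of measures $(\mu_k)$ on $P$ \emph{splits} if there are a
chart $\psi$, a subsequence $(k_i)$ and pairwise distinct values $y_i$ with
$\inf_i\mu_{k_i}(\psi^{-1}(y_i))>0$. If a part of a sequence splits, so does the
sequence. The next lemma lets us replace charts depending on $k$ by a single
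chart.

\begin{lemma}\label{common}
Let $\varphi_k$ be charts of the same length and kind, with $\varphi_k$ defined on
$\supp\mu_k$ and $\max_y\mu_k(\varphi_k^{-1}(y))\to0$. If $(\mu_k)$ does not
split, then there is a chart $\varphi$ of that length and kind such that, along a
subsequence,
\[
\mu_k\{x:\varphi(x)=\varphi_k(x)\}\to1 .
\]
\end{lemma}

\begin{proof}
We first note that a sequence of measures splits if infinitely many of its terms
give mass at least $c>0$ to pairwise disjoint cones $[s_k]$. Pick $x_k\in[s_k]$
and apply Lemma \ref{ramsey}. For $k\ne l$ the ordinal $\Delta(x_k,x_l)$ is
smaller than the lengths of $s_k$ and $s_l$. So the evaluation at the common
node of the fan, or the projection along the spine of the comb, is constant on
each cone, with different values on different cones.

For the identity chart there is nothing to prove. Let $\varphi_k=\chi_{t_k}$. By
Ramsey's theorem we may assume that the nodes $t_k$ are equal, pairwise
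incomparable, or strictly increasing. The first case gives the assertion, and in
the second the sequence splits. In the third case take $b$ extending all $t_k$,
and let $\xi_k$ be the length of $t_k$. Outside one fibre of $\chi_{t_k}$, all
points of $[t_k]$ satisfy $\Delta(x,b)=\xi_k$. Thus $\pi_b$ splits the sequence.

Next let $\varphi_k=\pi_{b_k}$. If $(b_k)$ has a constant subsequence, we are done.
Otherwise we may assume that $(b_k)$ is a comb with spine $b$, or that
$b,b_1,b_2,\dots$ form a fan of distinct points. Put $\delta_k=\Delta(b_k,b)$ and
$s_k=b_k\res(\delta_k+1)$. The cones $[s_k]$ are pairwise disjoint, so
$\mu_k([s_k])\to0$. The points with $\Delta(x,b_k)=\delta_k$ form one fibre of
$\pi_{b_k}$, so their mass also tends to zero. All other points satisfy
$\Delta(x,b_k)<\delta_k$, and for them $\pi_b(x)=\pi_{b_k}(x)$ by \eqref{agree}.

In general write $\varphi_k=\varphi_k'\circ\pi_{b_k}$ and use induction on the
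length. The masses of the fibres of $\pi_{b_k}$ tend to zero uniformly, so the
previous case gives $b$. Condition $\mu_k$ on the set where $\pi_b=\pi_{b_k}$,
and let $\nu_k$ be the image of the resulting measure under $\pi_b$. If a chart
$\psi$ splits $(\nu_k)$, then $\psi\circ\pi_b$ splits $(\mu_k)$. So the inductive
hypothesis applies to $(\nu_k)$ and $(\varphi_k')$, and gives a chart $\varphi'$.
Put $\varphi=\varphi'\circ\pi_b$.
\end{proof}

We shall use three further observations.

\smallskip

(a) \emph{Let $\varphi$ be a chart defined on the supports of the $\mu_k$, with
$\max_y\mu_k(\varphi^{-1}(y))\to0$. Then along a subsequence there are sets
$C_k\subset\supp\mu_k$ with $\mu_k(C_k)\to1$ and with pairwise disjoint images
$\varphi(C_k)$.} It suffices to choose each index so large that the preimage of
the finitely many values already used has small mass.

\smallskip

(b) \emph{Let the supports of the $\mu_k$ belong to $\cA_j$, and let a chart
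$\varphi$ map them onto pairwise disjoint sets. If the image measures are glued by
$(\cA_i)$, respectively by $(\cD^\xi_i)$, then $(\mu_k)$ is glued by $(\cA_i)$.}
Take the preimages, inside the supports, of the sets given by gluing. A fibre of
$\varphi$ in a union of these preimages lies in one support. Hence the unions
indexed by $\cS_\alpha$ satisfy (A1), for one sufficiently large index.

\smallskip

(c) \emph{Let $S_i\in\cA_j$, $i\in\N$, and suppose that for every $n$ some inner
chart of length $n$ is injective on $\bigcup_{i\ge n}S_i$. Then
$\bigcup_{i\in E}S_i\in\cA_{j+1}$ for all $E\in\cS_\alpha$.} This is (A2).

\begin{lemma}\label{split}
Every sequence of distinct point masses on $P$ is glued by $(\cA_i)$. So is every
splitting sequence of measures with supports in one family $\cA_j$.
\end{lemma}

\begin{proof}
Let $(x_k)$ be distinct points. We try to construct infinite sets
$\N=K_0\supset K_1\supset\dots$ and inner charts $\varphi_n$ of length $n$,
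injective on $\{x_k:k\in K_n\}$. Given $K_n$, apply Lemma \ref{ramsey} to the
points $\varphi_n(x_k)$, $k\in K_n$. If we get a fan, a terminal chart is
injective on infinitely many $x_k$, and (b) applies because the scale on $D_\xi$
is gluing. If we get a comb with spine $b$, continue with
$\varphi_{n+1}=\pi_b\circ\varphi_n$. If the construction never stops, choose
increasing $k_i\in K_i$ and apply (c) to $S_i=\{x_{k_i}\}$.

For a splitting sequence, condition the measures on the fibres
$\psi^{-1}(y_i)$. Their images under $\psi$ are distinct point masses on $P$ or on
some $D_\xi$, so (b) applies.
\end{proof}

\begin{lemma}\label{gluing}
The scale $(\cA_j)$ is gluing.
\end{lemma}

\begin{proof}
We use induction on the index of the family containing the supports. For
$\cA_0$ see Lemma \ref{split}. Let the measures $\mu_k$ have pairwise disjoint
supports in $\cA_{j+1}$. By Lemma \ref{split} we may assume that $(\mu_k)$ does
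not split. Applied to the identity chart, this gives $\max_x\mu_k(\{x\})\to0$. We
may also assume that all supports satisfy (A1), or all satisfy (A2).

In the first case we may assume that the charts $\varphi_k$ have the same length
and kind. If $\max_y\mu_k(\varphi_k^{-1}(y))$ does not tend to zero, a part of
$(\mu_k)$ is supported on fibres, which belong to $\cA_j$, and the inductive
hypothesis applies. Otherwise Lemma \ref{common} and (a) give a chart $\varphi$
and a part of $(\mu_k)$ whose supports are mapped by $\varphi$ onto pairwise
disjoint members of $\cA_j$, or of one family $\cD^\xi_j$. The image measures are
glued, by the inductive hypothesis or by the choice of the scale on $D_\xi$. Now
use (b).

In the second case let $E^k$ and $(A^k_m)$ be the witnesses. Passing to a
subsequence, assume that $E^k$ converges to a finite set $E$ and contains it. If
$\limsup_k\mu_k(A^k_m)>0$ for some $m\in E$, the inductive hypothesis applies to
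a part. Otherwise the sets $C_k=\bigcup_{m\in E^k\setminus E}A^k_m$ have mass
tending to $1$. Since $\min(E^k\setminus E)\to\infty$, we have
$d(C_k)\to\infty$. Conditioning on these sets, we may assume that
$d(\supp\mu_k)\to\infty$.

Fix $n$. For large $k$ some inner chart of length $n$ is injective on
$\supp\mu_k$, and the masses of its fibres are those of single points. So Lemma
\ref{common} and (a) can be applied along any subsequence. Doing this for
$n=1,2,\dots$, we obtain infinite sets $K_1\supset K_2\supset\dots$, inner charts
$\psi_n$ of length $n$, and sets $C^n_k\subset\supp\mu_k$, $k\in K_n$, such that
\[
\mu_k(C^n_k)\ge1-2^{-n-1},\qquad
\psi_n\text{ is injective on }\bigcup_{k\in K_n}C^n_k .
\]
Choose increasing $k_i\in K_i$ and put $S_i=\bigcap_{n\le i}C^n_{k_i}$. Then
$\mu_{k_i}(S_i)\ge1/2$ and $S_i\in\cA_{j+1}$. By (c) the sequence is glued.
\end{proof}

This proves Proposition \ref{product}. We turn to the induction on cardinals. Let
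$\omega\le\kappa<\kappa(\omega)$, and assume that $2^\mu$ is good for every
infinite cardinal $\mu<\kappa$.

\step{First inductive step: $\kappa$ is good}

A \emph{colouring} of an ordinal $\lambda\le\kappa$ is a map $f$ from the nonempty
finite subsets of $\lambda$ to $\{0,1\}$. A set $H$ is \emph{min-homogeneous} for
$f$ if, for $u\subset H$, the value $f(u)$ depends only on $\min u$ and $\#u$.
There is a colouring $g$ of $\kappa$ without infinite min-homogeneous sets.
Indeed, take $c$ without infinite homogeneous sets and put
$g(u)=c(u\setminus\{\min u\})$. If $H$ is min-homogeneous for $g$, then
$H\setminus\{\min H\}$ is homogeneous for $c$.

Put $\theta=\kappa$. Let $D_\xi$ consist of all maps $[\xi]^{<\infty}\to\{0,1\}$
and of one extra symbol, written $*$. This set is finite or has cardinality
$2^{|\xi|}$, so it is good. A node $t$ of length $\lambda$ determines a colouring
$f_t$ of $\lambda$ by
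\[
f_t(u\cup\{\xi\})=t(\xi)(u),\qquad u\in[\xi]^{<\infty},\ \xi<\lambda,
\]
where the value is $0$ if $t(\xi)=*$.

Let $f$ be a colouring of $\lambda$ and let $\beta<\lambda$. We define increasing
ordinals $p_\xi=p^\beta_\xi\le\beta$, and write $p(u)=\{p_\zeta:\zeta\in u\}$.
Suppose that $p_\zeta<\beta$ have been defined for all $\zeta<\xi$. Let $p_\xi$
be the least ordinal $\gamma$ above all of them such that
\begin{equation}\label{pivot}
f(p(u)\cup\{\gamma\})=f(p(u)\cup\{\beta\})\qquad
\text{for all nonempty }u\in[\xi]^{<\infty}.
\end{equation}
The ordinal $\beta$ is a candidate, so $p_\xi\le\beta$. The process stops at some
$\eta\le\beta$ with $p_\eta=\beta$. Define the \emph{code} $x=R(f,\beta)\in P$ by
\[
x(\xi)(u)=f\big(p(u\cup\{\xi\})\cup\{\beta\}\big)\quad(\xi<\eta),\qquad
x(\xi)=*\quad(\xi\ge\eta).
\]
It depends only on the restriction of $f$ to subsets of $\beta+1$.

The right-hand side of \eqref{pivot} equals $f_x(u)$, which is determined by
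$x\res\xi$. By induction this gives the following fact.
\begin{itemize}
\item[(R)] If $R(f,\beta)\res\xi=R(f,\beta')\res\xi$ and this node does not
contain $*$, then $p^\beta_\zeta$ and $p^{\beta'}_\zeta$ are defined and equal
for all $\zeta\le\xi$.
\end{itemize}
In particular $R(f,\cdot)$ is injective. For a node $t$ of length $\delta+1$ put
\[
G(t)=R(f_t,\delta).
\]
If $s$ is a proper initial segment of $t$, of length $\zeta+1$, then
$G(s)=R(f_t,\zeta)\ne G(t)$. So \eqref{chain} holds. By Proposition
\ref{product} it remains to show that $\{R(g,\beta):\beta<\kappa\}$ contains no
persistent set.

Call $(f,B)$ a \emph{bad pair on $\lambda$} if $f$ is a colouring of
$\lambda\le\kappa$ without infinite min-homogeneous sets, $B\subset\lambda$ is
countable, and $\{R(f,\beta):\beta\in B\}$ is persistent. We must show that
there are no bad pairs. Suppose that there are, and let $\lambda$ be the least
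ordinal carrying one.

\begin{lemma}\label{descent}
For every bad pair $(f,B)$ on $\lambda$ there are a bad pair $(f',B')$ on
$\lambda$, a bijection $h:B\to B'$ and a strictly increasing map
$\rho:\lambda\to\lambda$ such that $\rho(h(\beta))\le\beta$ for $\beta\in B$, and
\begin{equation}\label{end}
f\big(\rho(u\cup\{\xi\})\big)=f'(u)\qquad
\text{for all nonempty }u\in[\xi]^{<\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Write $x_\beta=R(f,\beta)$, and exhaust $B$ by increasing finite sets $B_r$. For
each $r\ge1$ choose an inner chart of length $r$ injective on
$\{x_\beta:\beta\in B_r\}$, and let $\pi_{b_r}$ be its first projection. Fix a
free ultrafilter on $\N$. Define a linear order on $B$ by
\[
\beta\prec\gamma\quad\text{if}\quad
\Delta(x_\beta,b_r)<\Delta(x_\gamma,b_r)\ \text{ for most }r .
\]
If $\beta\prec\gamma$, then for most $r$ we have
$\Delta(x_\beta,b_r)=\Delta(x_\beta,x_\gamma)$, and $b_r$ agrees with $x_\gamma$ up
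to and including this coordinate. Hence for every $\beta$ which is not
$\prec$-largest there are an ordinal $h(\beta)$ and a node $t_\beta$ such that
\[
h(\beta)=\Delta(x_\beta,b_r),\qquad t_\beta=b_r\res(h(\beta)+1)\qquad
\text{for most }r .
\]
The map $h$ is strictly increasing with respect to $\prec$, so $\prec$ is a
well-order. The nodes $t_\beta$ form a chain. The point $x_\beta$ agrees with
$t_\beta$ below $h(\beta)$, and $x_\gamma$ extends $t_\beta$ whenever
$\beta\prec\gamma$.

Let $C=B$ if $B$ has no $\prec$-largest element. Otherwise let $C$ consist of the
first $\omega$ elements of $B$. Let $t$ be the union of the nodes $t_\beta$,
$\beta\in C$, let $\lambda'$ be its length, and put $f'=f_t$. Each of these
$t_\beta$ is extended by infinitely many distinct codes, while a node containing
$*$ is extended by at most one code. So $t$ does not contain $*$.

For $\xi<\lambda'$ choose $\beta\in C$ with $\xi\le h(\beta)$ and put
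$\rho(\xi)=p^\beta_\xi$. By (R) this is defined and does not depend on $\beta$.
The map $\rho:\lambda'\to\lambda$ is strictly increasing, so
$\lambda'\le\lambda$. Also $\rho(h(\beta))\le\beta$, and \eqref{pivot} gives
\eqref{end} for $\xi<\lambda'$.

By \eqref{end}, $\rho$ maps min-homogeneous sets for $f'$ to min-homogeneous sets
for $f$. So $f'$ has no infinite min-homogeneous set. For $\beta\in C$ and most
$r$,
\[
\pi_{b_r}(x_\beta)=G(t_\beta)=R(f',h(\beta)).
\]
Removing the first projection from the chosen charts, we see that these points
form a persistent set. Thus $(f',h(C))$ is a bad pair on $\lambda'$, and
minimality gives $\lambda'=\lambda$.

If $B$ had a $\prec$-largest element $\gamma$, then $x_\gamma$ would extend $t$.
Since $t$ does not contain $*$, this would give $\lambda'\le\gamma<\lambda$.
Hence $C=B$, and we take $B'=h(B)$.
\end{proof}

Starting from a bad pair $(f_0,B_0)$ on $\lambda$, apply Lemma \ref{descent}
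repeatedly. We obtain bad pairs $(f_n,B_n)$, bijections $h_n:B_n\to B_{n+1}$ and
maps $\rho_n$. Put
\[
Q_n=\rho_0\circ\dots\circ\rho_{n-1},\qquad
\sigma_n=Q_n\circ h_{n-1}\circ\dots\circ h_0:B_0\to\lambda .
\]
Each $\sigma_n$ is injective, and $\sigma_{n+1}(\beta)\le\sigma_n(\beta)$. So for
each $\beta\in B_0$ the ordinals $\sigma_n(\beta)$ are eventually constant, and
their eventual values are distinct for distinct $\beta$. These values form an
infinite set $H$. The ranges of the maps $Q_n$ decrease, so each of them contains
$H$.

If $v\subset H$ has $n+1$ elements, then $n$ applications of \eqref{end} give
\[
f_0(v)=f_n\big(\{Q_n^{-1}(\min v)\}\big).
\]
Thus $H$ is min-homogeneous for $f_0$. This contradiction shows that $\kappa$ is
good.

\step{Second inductive step: $2^\kappa$ is good}

Put $\theta=\kappa$, $D_0=\kappa$, and let $D_\xi$ be a copy of $\{0,1\}$ for
$0<\xi<\kappa$. These sets are good by the first step, and $|P|=2^\kappa$. For a
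node $t$ of length $\delta+1$ put $G(t)=(\delta,0,0,\dots)$. Then \eqref{chain}
holds and the range of $G$ is a fan. So a composition of two projections takes at
most two values, and no subset of $P$ is persistent. By Proposition
\ref{product} the set $P$ is good. The proof of Theorem \ref{comb} is complete.
\qed

\begin{remark}
Neither the mass nor the index provided by gluing is claimed to be uniform, and
the constant of the spreading model in Theorem \ref{main} depends on the
sequence. This freedom allows us to pass to a heavy fibre or piece in Lemma
\ref{gluing}, instead of keeping entire supports as in the multiplication of
\cite{blt}. We also need no bounds on the Cantor--Bendixson indices of the
families.
\end{remark}

\section{The uniformly convex case}

The weights in \eqref{norm} and the property in Remark \ref{double} were chosen so
that the space has a nontrivial lower estimate. Convexification, as in
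\cite{fj}, then gives the following.

\begin{theorem}\label{uc}
Let $\omega\le\kappa<\kappa(\omega)$ and $1<p<\infty$. There is a uniformly convex
Banach space of density $\kappa$ with an unconditional basis, not containing
$\ell_p$, in which every normalized weakly null sequence has a subsequence
generating an $\ell_p^1$-spreading model. In particular it contains no
subsymmetric sequence.
\end{theorem}

\begin{proof}
Let $X$ be the space defined by \eqref{norm} for $\alpha=1$. We use two standard
properties of Tsirelson's space $T_1$, see \cite{cs}. Shifting a vector to the
right does not decrease its norm, and $T_1$ is $2$-concave, with some constant
$M$.

Let $x_1,\dots,x_{2^m}\in c_{00}(\kappa)$ be normalized and disjointly supported,
and let $x$ be their sum. The union of $2^m$ members of $\cF_j$ belongs to
$\cF_{j+m}$, so $|x|_{j+m}\ge\sum_k|x_k|_j$. Hence
\[
\|x\|\ge\Big(\frac34\Big)^m\Big\|\sum_kV(x_k)\Big\|
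\ge\Big(\frac34\Big)^m\Big\|\Big(\sum_kV(x_k)^2\Big)^{1/2}\Big\|
\ge\frac1M\Big(\frac{3\sqrt2}{4}\Big)^m .
\]
As $3\sqrt2>4$, the lattice $X$ does not contain the spaces $\ell_\infty^n$
uniformly on disjoint vectors. By \cite[Theorems 1.f.12 and 1.f.7]{lt2}, it is
therefore $q$-concave for some $q<\infty$.

Let $X^{(p)}$ be the $p$-convexification of $X$, with the norm
$\||x|^p\|^{1/p}$. It has density $\kappa$, and it is $p$-convex and
$pq$-concave. By \cite[Proposition 1.d.8 and Theorem 1.f.1]{lt2} it has an
equivalent uniformly convex lattice norm. For disjointly supported vectors,
\[
\Big\|\sum a_kx_k\Big\|_{X^{(p)}}^p=\Big\|\sum|a_k|^p|x_k|^p\Big\|_X .
\]
By Lemma \ref{spread}, every normalized disjointly supported sequence of finitely
supported vectors in $X^{(p)}$ has a subsequence generating an
$\ell_p^1$-spreading model. No such sequence is equivalent to the basis of
$\ell_p$, since $X$ does not contain $\ell_1$. Every normalized weakly null
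sequence has a subsequence equivalent to a sequence of this form, so both
statements hold for weakly null sequences. They are unaffected by renorming, and
Proposition \ref{easy} gives the last assertion.
\end{proof}

\end{document}
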